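# Minimax Rates for Network Experiments with Low-Order Interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Experimenters often assume that spillovers involve only low-order interactions among the treatments of a unit's neighbors. It has been unknown how much precision this assumption buys when both the design and the estimator are chosen optimally. We determine the minimax exponent for every fixed order. Consider the global average treatment effect on the hardest network with $n$ units and neighborhoods of size at most $d\le\sqrt n$. Up to a factor $d^{o(1)}$, the minimax mean squared error is $d/n$ under additive interference and $d^{5/4}/n$ under interactions of any fixed order $\beta\ge2$. Without an order restriction it is $d^2/n$. For $\beta\ge2$, optimal estimators must be nonlinear: the best rate for linear estimators, over all designs, is $d^{3/2}/n$. We also find the exponents for $d>\sqrt n$, and we determine the additive rate on every individual network up to a factor $O(\log^2d)$. All upper bounds for low-order models are attained by unbiased procedures that run in polynomial time.

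## 1 Introduction

In a network experiment, a unit's outcome depends on the treatments of its neighbors. To learn the effect of treating everyone rather than no one, the experimenter would like to see some neighborhoods fully treated and others fully untreated. Overlapping neighborhoods make this difficult.

Kandiros, Harshaw and Sävje (2026) measure the difficulty by the minimax risk over all designs and estimators. They study arbitrary neighborhood interference (ANI), in which an outcome may be any function of the neighboring treatments. When neighborhoods have size at most $d$, their upper bound for the global average treatment effect (GATE) is $O(d^2/n)$. This is uninformative once $d$ reaches $\sqrt n$.

A common response is to assume more structure. In the *order-$\beta$ model*, each outcome is a polynomial of degree at most $\beta$ in the neighboring treatments, with coefficients that vary freely across units. The case $\beta=1$ is additive interference. Partly treated neighborhoods are now informative, so better rates should be possible. Yet, as far as we know, no single experiment without side information has been shown to improve on the exponent in $d^2/n$ for all networks, even for $\beta=1$.

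This paper finds the optimal exponents.

**Main Result (Informal).** *Consider the minimax risk for the GATE, with bounded outcomes, on the hardest network with $n$ units and neighborhoods of size at most $d$. Up to a factor $d^{o(1)}$, it is as follows.*

| Model | Estimators | $d\le\sqrt n$ | $d\ge\sqrt n$ |
|---|---|---|---|
| additive | all | $d/n$ | $d/n$ |
| fixed order $\beta\ge2$ | all | $d^{5/4}/n$ | $(d/n)^{3/4}$ |
| fixed order $\beta\ge2$ | linear | $d^{3/2}/n$ | $(d/n)^{1/2}$ |
| ANI | all | $d^2/n$ | $1$ |

The exponent jumps when pairwise interactions are allowed and then stays the same at every fixed order. The third row covers all estimators that are affine in the observed outcomes, including the Horvitz–Thompson, Hájek, pseudoinverse and least squares estimators. No choice of design makes them rate optimal for $\beta\ge2$.

The main technical contribution is the procedure behind the second row. It resolves conflicts one treatment at a time and removes their average effect by polynomial extrapolation. Pilot units inside the same experiment learn the largest remaining errors, which are then subtracted. The design keeps each pilot's outcome independent of the errors it corrects, although the pilots share treatments with everyone else.

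### 1.1 Illustration of Main Results

The first corollary shows that a low-order assumption removes the barrier at $d=\sqrt n$.

**Corollary 1.1.** *Fix $\beta$ and $\delta>0$. Under the order-$\beta$ model, the GATE can be estimated consistently on every sequence of networks with $d\le n^{1-\delta}$.*

At $d=\sqrt n$, the worst-case ANI risk does not tend to zero. Under any fixed order $\beta\ge2$ it is $n^{-3/8+o(1)}$, and the best linear estimator attains $n^{-1/4+o(1)}$.

For additive interference, the analysis applies network by network.

**Corollary 1.2.** *If all neighborhoods of a network have size $d$, the minimax risk for the GATE under additive interference lies between $d/(4n)$ and $O(d\log d/n)$.*

An expander is therefore almost as easy as a union of disjoint cliques. Both corollaries are proved in Section 5.

### 1.2 Related Work

We use the minimax risk of Kandiros, Harshaw and Sävje (2026), who define it for general outcome models and analyze it under ANI. Their upper bounds build on the Conflict Graph Design of Kandiros et al. (2024). Karwa and Airoldi (2026) treat general exposure mappings, and obtain matching bounds for the GATE on graphs of restricted growth. Both theories ask which potential outcomes can be observed together. A low-order model imposes linear relations among potential outcomes, so an outcome can be estimated without being observed.

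Additive interference is studied by Sussman and Airoldi (2017), and by Yu et al. (2022), who use baseline measurements. Jiang and Wang (2023) mix cluster and Bernoulli randomization. They obtain an upper bound of order $d^2/n$, and a lower bound of order $d^{3/2}/n$ within their class of procedures. Borusyak, Hull and Munro (2026) optimize a design and a regression estimator under a linear exposure mapping.

Cortez, Eichhorn and Yu (2022) introduced the order-$\beta$ model and applied polynomial extrapolation across the stages of a rollout. For a single Bernoulli experiment, Cortez-Rodriguez, Eichhorn and Yu (2023) obtain variance $O(d^{\beta+2}/n)$, along with a lower bound for that design. Eichhorn et al. (2024) extend their estimator to cluster designs. Our model and boundedness assumption are those of the last paper, on undirected networks.

Several tools come from elsewhere. We use soft thresholding, whose advantage over linear estimation on $\ell_p$ balls is classical (Donoho and Johnstone, 1994). We also use a version of Lepski's (1990) method, cross-fitting (Chernozhukov et al., 2018), decoupling (de la Peña and Giné, 1999), and the van Trees argument (Gill and Levit, 1995). Our coefficient bounds are forms of Littlewood's (1930) inequalities. Eskenazis and Ivanisvili (2022) combined such inequalities with thresholding to learn low-degree polynomials from independent samples.

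## 2 Minimax Theory for Low-Order Interactions

### 2.1 Preliminaries: Model and Estimands

Let $G$ be an undirected network on $[n]$. The neighborhood $N_i$ consists of $i$ and its neighbors, so $j\in N_i$ if and only if $i\in N_j$. Throughout, $|N_i|\le d$ and $3\le d\le n$.

**Definition 1.** The *order-$\beta$ model* $\mathcal M_\beta(G)$ contains all $y=(y_1,\dots,y_n)$ such that each $y_i:\{0,1\}^n\to[-1,1]$ is a polynomial of degree at most $\beta$ in $(z_j)_{j\in N_i}$.

Taking $\beta=\infty$ gives ANI with bounded outcomes. A *contrastive effect* has the form
$$\tau(y)=\frac1n\sum_{i}\big(y_i(e_{i,1})-y_i(e_{i,0})\big),\qquad e_{i,1},e_{i,0}\in\{0,1\}^{N_i}.$$
The GATE takes $e_{i,1}=\mathbf 1$ and $e_{i,0}=\mathbf 0$.

### 2.2 Minimax Risk

A *procedure* draws one assignment $Z$, possibly together with auxiliary random variables. It then computes an estimate $\hat\tau$ from these and the outcomes $Y_i=y_i(Z)$. It is *linear* if $\hat\tau$ is affine in $Y$, with coefficients that may depend on $Z$ and the auxiliary variables. The minimax risk is
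$$\mathcal R_\beta(G,\tau)=\inf_{\text{procedures}}\ \sup_{y\in\mathcal M_\beta(G)}\mathbb E\big(\hat\tau-\tau(y)\big)^2 .$$
We omit $\tau$ when it is the GATE. We write $\mathcal R_\beta(n,d)$ for the maximum of $\mathcal R_\beta(G)$ over networks as above. A superscript "lin" restricts the infimum to linear procedures. The symbols $\lesssim,\gtrsim,\asymp$ hide absolute constants.

### 2.3 Packings and the Cover Degree

A *packing* is a vector $\pi\in[d^{-2},1]^n$ with $\sum_{i\in N_j}\pi_i\le1$ for every $j$. If units are sampled with probabilities $\pi_i$, each treatment affects at most one sampled unit on average. One packing is $\pi_i=1/d$.

A second packing adapts to the network. Repeatedly choose the $j$ for which $N_j$ contains the most unassigned units, and assign those units to $j$ as a group. Let $d_i^{\rm cov}$ be the size of the group containing $i$. The *cover degree* is
$$d_{\rm cov}(G)=\frac1n\sum_i d_i^{\rm cov}.$$

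When the $k$th last unit of any $N_j$ is assigned, at least $k$ units of $N_j$ are available, so its group has size at least $k$. Hence $\sum_{i\in N_j}1/d_i^{\rm cov}\le H_d$, the $d$th harmonic number. This is Chvátal's (1979) argument, and it shows that $\pi_i=1/(H_d\,d_i^{\rm cov})$ is a packing.

## 3 Lower Bounds on the Minimax Risk

### 3.1 Lower Bound using Shared Treatments

Units that respond to the same treatment can behave like a single unit. This gives a bound on every network.

**Theorem 3.1.** *For every $G$ and $\beta\ge1$, we have $\mathcal R_\beta(G)\ge d_{\rm cov}(G)/n$.*

*Proof.* Draw independent uniform signs $\gamma_{j,0},\gamma_{j,1}$, and put $y_i(z)=\gamma_{j,z_j}$ if $i$ is assigned to $j$. Under any assignment $z$, the signs $\gamma_{j,1-z_j}$ are independent of the data. The posterior variance of $\tau$ is therefore at least $n^{-2}$ times the sum of the squared group sizes. That sum is $n\,d_{\rm cov}(G)$. ∎

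### 3.2 Lower Bound using Pairwise Interactions

With pairwise interactions, one treatment can switch a unit between two unrelated linear responses. The experimenter must extrapolate one response to full treatment and the other to full control, using the same treatments.

**Theorem 3.2.** *Let $\kappa=\min(d,n/d)$. There is a network $G$ on $n$ units, with neighborhoods of size at most $d$, such that*
$$\mathcal R_2(G)\gtrsim\frac dn\,\kappa^{1/4},\qquad \mathcal R^{\rm lin}_2(G)\gtrsim\frac dn\,\kappa^{1/2},\qquad \mathcal R_\infty(G)\gtrsim\frac dn\,\kappa .$$

The network has groups of units, and each pair of groups in a block shares one treatment. If group $i$ needs that treatment on and group $a$ needs it off, exactly one of them loses. Write $\ell_{ia}=1$ when $i$ loses. The next lemma says that, on one of the two sides, the losses are nearly collinear with the intercept.

**Lemma 3.3.** *Let $P_0,P_1$ partition $[m]$, and suppose $\ell_{ia}+\ell_{ai}=1$ for all $i\in P_1$ and $a\in P_0$. For every $\lambda>0$ there are $b\in\{0,1\}$ and $v\in\mathbb R^m$ with*
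$$\sum_{i\in P_b}\Big(1-\frac1m\sum_a\ell_{ia}v_a\Big)^2+\lambda\|v\|^2\le m\sqrt\lambda .$$

The lemma holds for every assignment, so one prior serves against all designs. Both results are proved in Appendix A.

## 4 Upper Bounds on the Minimax Risk

### 4.1 Additive Interference

**Theorem 4.1.** *For every $G$ and every packing $\pi$, there is a polynomial-time linear procedure that is unbiased for the GATE on $\mathcal M_1(G)$ and satisfies*
$$\operatorname{Var}(\hat\tau)\lesssim\frac{\log d}{n^2}\sum_i\frac1{\pi_i}.$$

Each unit draws an independent Gaussian variable, which slightly shifts the treatment probabilities of its whole neighborhood. The estimator weights the unit's outcome by the same variable. The weights are independent across units, so the unknown baselines contribute little variance. The proof is in Appendix B.1.

### 4.2 Interactions of Higher Order

**Theorem 4.2.** *Fix $\beta<\infty$ and $\varepsilon>0$. Let $G$ be a network, $\tau$ a contrastive effect and $\pi$ a packing, and put $\kappa_\pi=\min(d,1+\sum_i\pi_i)$. There is a polynomial-time procedure that is unbiased on $\mathcal M_\beta(G)$ and satisfies*
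$$\operatorname{Var}(\hat\tau)\le C_{\beta,\varepsilon}\,d^{\varepsilon}\,\frac{\kappa_\pi^{1/4}}{n^2}\sum_i\frac1{\pi_i}.$$
*A linear procedure has the same properties with $\kappa_\pi^{1/2}$ in place of $\kappa_\pi^{1/4}$.*

The proof first subsamples the units so that each treatment affects boundedly many of them. We call the retained units *agents*.

**Definition 2.** A *$(K,D)$-sparse instance*, with $D\ge2$, is a set $V\subseteq[n]$ of agents together with targets $e_i\in\{0,1\}^{N_i}$. Each set $V_j=\{i\in V:j\in N_i\}$ must have size at most $K$. For $i\in V$, the set $\Gamma(i)=\{a\in V\setminus\{i\}:N_a\cap N_i\neq\emptyset\}$ must have size at most $D$.

**Proposition 4.3.** *Fix $\beta$, $K$ and $\varepsilon>0$. Every $(K,D)$-sparse instance admits a design and, for each $A\subseteq V$, an estimator with the following property. Let $f_i:\{0,1\}^{N_i}\to[-1,1]$, $i\in A$, have degree at most $\beta$. Given the outcomes $(f_i(Z))_{i\in A}$, the estimator is unbiased for $\sum_{i\in A}f_i(e_i)$ and has variance at most $C_{\beta,K,\varepsilon}D^{1/4+\varepsilon}|A|$.*

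*Another design admits linear unbiased estimators with variance at most $C_{\beta,K}D^{1/2}|A|$. Both procedures run in polynomial time.*

To see where the exponents come from, suppose a fraction $\eta$ of the agents supplies the main estimate. Sampling costs $1/\eta$ in variance per agent. After extrapolation, the conflicts among these agents leave an error that is a polynomial in independent centered variables, with unknown coefficients. This error costs $\eta D$, and balancing the two costs gives $D^{1/2}$.

A bounded polynomial has few large coefficients, and the pilots can learn them. After this correction, the terms involving one agent cost about $\eta D^{1/2}$, which suggests $\eta=D^{-1/4}$. At that value, the terms with two agents cost about $\eta^2D^{3/4}$ and the rest cost $\eta^3D$. All four costs equal $D^{1/4}$.

Appendix B.2 deduces the theorem from the proposition, and Appendix C proves the proposition.

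## 5 Tightness of Minimax Analysis

We can now state the main result precisely.

**Theorem 5.1.** *Let $\kappa=\min(d,n/d)$, $2\le\beta<\infty$ and $\varepsilon>0$. Then*
$$\frac dn\lesssim\mathcal R_1(n,d)\lesssim\frac{d\log d}n,\qquad\qquad \mathcal R_\infty(n,d)\asymp\frac dn\,\kappa,$$
$$\frac dn\,\kappa^{1/4}\lesssim\mathcal R_\beta(n,d)\le C_{\beta,\varepsilon}\,\frac{d^{1+\varepsilon}}n\,\kappa^{1/4},$$
$$\frac dn\,\kappa^{1/2}\lesssim\mathcal R^{\rm lin}_\beta(n,d)\le C_{\beta,\varepsilon}\,\frac{d^{1+\varepsilon}}n\,\kappa^{1/2}.$$
*Moreover, every network satisfies*
$$\frac{d_{\rm cov}(G)}n\le\mathcal R_1(G)\lesssim\frac{d_{\rm cov}(G)\log^2d}n,\qquad \mathcal R_\beta(G)\le C_{\beta,\varepsilon}\,d^{1/4+\varepsilon}\,\frac{d_{\rm cov}(G)}n .$$

*Proof.* The lower bounds follow from Theorems 3.1 and 3.2, since the models grow with $\beta$. For $\mathcal R_1(n,d)$, use $\lfloor n/d\rfloor$ disjoint cliques of size $d$, for which $d_{\rm cov}\ge d/2$.

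For finite orders, apply Theorems 4.1 and 4.2 to the two packings of Section 2.3. The packing $\pi_i=1/d$ has $\kappa_\pi\le2\kappa$.

For $\beta=\infty$, Kandiros, Harshaw and Sävje (2026, Corollary 1.2) bound the risk by a constant times $(\lambda(G^2)+1)/n$. Here $\lambda(G^2)\le d^2$ is the largest adjacency eigenvalue of the two-hop graph. The zero estimator has risk at most $4$. ∎

Corollary 1.1 follows because the risk is at most $C_{\beta,\varepsilon}d^\varepsilon(d/n)^{3/4}$. For Corollary 1.2, note that while at least half the units are unassigned, some neighborhood contains at least $d/2$ of them. Hence $d_{\rm cov}\ge d/4$.

## 6 Conclusion

Low-order assumptions improve the minimax rate by a polynomial factor, and the worst-case exponent depends only on whether interactions are present. When they are, the full gain requires a nonlinear estimator.

Three questions remain. The first is whether the factor $d^\varepsilon$ can be removed. The second is the rate on an individual network for $\beta\ge2$, which we determine only within a factor $d^{1/4+\varepsilon}$. The third is how the rate changes when $\beta$ grows with $d$. The additive procedure is simple to run, but the constants in Theorem 4.2 are very large, and practical use would need a simpler construction.

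# Appendix

## A Lower Bounds on the Minimax Risk

### A.1 Near Collinearity (Lemma 3.3)

If some $P_b$ is empty, take that $b$ and $v=0$. Otherwise let $L_b=(\ell_{ia}/m)_{i\in P_b,\,a\in P_{1-b}}$. Let $v_b$ minimize $\|\mathbf 1-L_bv\|^2+\lambda\|v\|^2$, with minimum $Q_b$ and residual $q_b=\mathbf 1-L_bv_b$.

The normal equations $L_b^\top q_b=\lambda v_b$ give $Q_b=\langle q_b,\mathbf 1\rangle$. Every entry of $L_1+L_0^\top$ equals $1/m$. By Cauchy–Schwarz,
$$\frac{Q_0Q_1}m=q_1^\top(L_1+L_0^\top)q_0=\lambda\langle v_1,q_0\rangle+\lambda\langle q_1,v_0\rangle\le\sqrt{\lambda Q_0Q_1}.$$
Thus $\min(Q_0,Q_1)\le m\sqrt\lambda$. Extend the corresponding $v_b$ by zeros. ∎

### A.2 The Hard Network (Theorem 3.2)

**The network.** Put $h=\lfloor(d-1)/2\rfloor\ge d/4$ and $m=\min(h,\lfloor n/(2h)\rfloor)\ge\kappa/4$. A *block* consists of:

- $m$ groups of $h$ units each;
- for each group, a *switch* unit adjacent to all its members;
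- for each pair of groups, a *link* unit adjacent to all members of both.

A block has at most $2mh$ units, and its neighborhoods have size at most $2h+1\le d$. Take $B=\lfloor n/(2mh)\rfloor\ge1$ disjoint blocks and leave the other units isolated. Then $n/4\le Bmh\le n/2$.

Members of a group will share one outcome function, and all other outcomes are zero. Within a block, let $b_i$ be the treatment of the switch of group $i$. Let $\ell_{ia}$ indicate that the treatment of the link $\{i,a\}$ differs from $b_i$, and set $\ell_{ii}=0$. Under any assignment, the sets $P_b=\{i:b_i=b\}$ satisfy the hypothesis of Lemma 3.3.

We use priors that are independent across blocks. The design does not depend on $y$, so it suffices to bound the Bayes risk for each fixed assignment and each fixed value of the auxiliary variables.

**All estimators.** Let $k=\lceil\sqrt m\rceil$, and draw $J_1,\dots,J_k$ independently and uniformly from $[m]$. Draw $\mu_i$, $\alpha^b$ and $c_l^b$ independently from the density $\cos^2(\pi x/2)$ on $[-1,1]$. This density is continuously differentiable on $\mathbb R$ and has finite Fisher information. Give group $i$ the outcome
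$$y_i=\frac13\Big(\mu_i+\alpha^{b_i}+\frac1k\sum_{l=1}^kc_l^{b_i}\,\ell_{iJ_l}\Big).\tag{1}$$
Each term depends on at most two treatments, so $y\in\mathcal M_2(G)$. The block contributes $mh(\alpha^1-\alpha^0)/(3n)$ to $\tau$.

Take $b$ and $v$ from Lemma 3.3 with $\lambda=3/\sqrt m$. Given the indices $J$, consider the direction
$$\dot\alpha^b=1,\qquad \dot c_l^b=-v_{J_l},\qquad \dot\mu_i=-1+\frac1k\sum_l v_{J_l}\ell_{iJ_l}\quad(i\in P_b),$$
with all other coordinates zero. Reverse its sign if $b=0$. Moving the parameters in this direction changes no observed outcome. Averaged over $J$, its squared length is at most
$$1+\sum_{i\in P_b}\Big(1-\frac1m\sum_a\ell_{ia}v_a\Big)^2+\Big(\frac km+\frac1k\Big)\|v\|^2\le1+m\sqrt\lambda\le3m^{3/4}.$$

Let $\zeta$ collect the continuous parameters of all blocks, and let $\dot\zeta$ collect these directions. The derivative of $\tau$ along $\dot\zeta$ is $Bmh/(3n)\ge1/12$. Let $S$ be minus the derivative of the log prior density along $\dot\zeta$. Then $\mathbb ES^2\lesssim Bm^{3/4}$, and integration by parts gives $\mathbb E[S\tau]\ge1/12$.

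Given $J$, any estimator is constant on lines parallel to $\dot\zeta$. The derivative of the density integrates to zero on each such line. Hence $\mathbb E[S\hat\tau]=0$ whenever the Bayes risk is finite. Cauchy–Schwarz now gives
$$\mathbb E(\hat\tau-\tau)^2\gtrsim\frac1{Bm^{3/4}}\gtrsim\frac dn\,\kappa^{1/4}.$$

**Linear estimators.** Use (1) with $k=1$, and put $\tilde c_a^b=\sqrt m\,c_1^b\,\mathbf 1\{J_1=a\}$. Then
$$3y_i=\mu_i+\alpha^{b_i}+m^{-1/2}\sum_a\tilde c_a^{b_i}\ell_{ia}.$$
Let $\zeta$ now collect the variables $\mu_i,\alpha^b,\tilde c_a^b$. They are centered and uncorrelated, with a common variance $\sigma^2$ that is an absolute constant.

Take $b$ and $v$ from Lemma 3.3 with $\lambda=1/m$. Set $\dot\alpha^b=1$, $\dot{\tilde c}_a^b=-v_a/\sqrt m$, and $\dot\mu_i=-1+\frac1m\sum_a\ell_{ia}v_a$ for $i\in P_b$, again reversing the sign if $b=0$. The data are constant along $\dot\zeta$, and $\|\dot\zeta\|^2\le2B\sqrt m$.

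The error of a linear estimator therefore has the form $w_0+\langle w,\zeta\rangle$ with $|\langle w,\dot\zeta\rangle|\ge1/12$. Its mean square is at least
$$\sigma^2\|w\|^2\gtrsim\frac1{B\sqrt m}\gtrsim\frac dn\,\kappa^{1/2}.$$

**Arbitrary interference.** Take $y_i=\alpha^{b_i}\prod_a(1-\ell_{ia})$. If some group in $P_1$ has no loss, then every group in $P_0$ has a loss. So in each block, one of $\alpha^0,\alpha^1$ is independent of the data. The posterior variance is at least $\sigma^2B(mh/n)^2\gtrsim d\kappa/n$. ∎

## B Upper Bounds on the Minimax Risk

### B.1 The Gaussian Design (Theorem 4.1)

Write $x_j=2Z_j-1$ and $Y_i=a_i+\sum_{j\in N_i}c_{ij}x_j$. Boundedness gives $|a_i|+\sum_j|c_{ij}|\le1$, and the GATE is $\frac2n\sum_{i,j}c_{ij}$.

Draw independent standard Gaussians $g_i,g_j'$, and define the standard Gaussians
$$X_j=\sum_{i\in N_j}\sqrt{\pi_i}\,g_i+\Big(1-\sum_{i\in N_j}\pi_i\Big)^{1/2}g'_j .$$
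Let $\Lambda=4\sqrt{\log d}$, and let $p_j$ be $X_j/\Lambda$ clipped to $[-1,1]$. Given the Gaussians, draw the signs $x_j$ independently with means $p_j$.

Gaussian integration by parts gives $\mathbb E[g_ix_j]=\gamma\sqrt{\pi_i}/\Lambda$ for $j\in N_i$, where $\gamma=\Pr(|X_j|\le\Lambda)\ge1/2$. Hence
$$\hat\tau=\frac{2\Lambda}{\gamma n}\sum_i\frac{g_iY_i}{\sqrt{\pi_i}}$$
is unbiased.

Put $P=\sum_i1/\pi_i$, and write $x_j=X_j/\Lambda+(x_j-p_j)+r_j$, where $r_j=p_j-X_j/\Lambda$. The sum in $\hat\tau$ splits into four parts.

1. The baselines contribute variance $\sum_ia_i^2/\pi_i\le P$.
2. The terms $X_j/\Lambda$ give a Gaussian quadratic form. Its matrix has one row of norm at most $\pi_i^{-1/2}$ for each $i$, so its variance is at most $2P$.
3. The terms $x_j-p_j$ are independent and centered given the Gaussians. They contribute at most $\sum_{i,j}c_{ij}^2/\pi_i\le P$.
4. The clipping errors satisfy $\mathbb Er_j^4\lesssim e^{-\Lambda^2/2}=d^{-8}$. The $i$th summand thus has second moment $\lesssim d^{-4}/\pi_i$. It is independent of each summand at distance more than four, which leaves at most $d^4$. This part has variance $\lesssim P$.

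Therefore $\operatorname{Var}(\hat\tau)\lesssim\Lambda^2P/n^2$. ∎

### B.2 Reduction to Sparse Instances (Theorem 4.2)

Assume $\varepsilon\le1/4$, and let $C$ denote constants depending on $\beta$ and $\varepsilon$. Put $\rho_i=d^{-\varepsilon}\pi_i$, $P=\sum_i1/\rho_i$ and $K=\lceil7/\varepsilon\rceil$.

**Sampling.** Include each unit in a set $I$ independently with probability $\rho_i$. By a fair coin, give it either the target $e_i=e_{i,1}$ and sign $\varsigma_i=1$, or the target $e_i=e_{i,0}$ and sign $\varsigma_i=-1$.

Call $i\in I$ *crowded* if $|N_j\cap I|>K$ for some $j\in N_i$. A union bound gives
$$\Pr(i\text{ is crowded}\mid i\in I)\le d\cdot d^{-\varepsilon K}\le d^{-6}.$$

For crowded $i$, let $n_i\le d^2$ count the crowded units whose neighborhoods meet $N_i$, including $i$. Draw independent uniform priorities, and retain $i$ if it has the highest priority among these $n_i$ units. Retain all uncrowded units of $I$, and set $n_i=1$ for them.

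Let $V$ be the retained set. If $|N_j\cap I|>K$, at most one unit of $N_j$ is retained. So for nonempty $I$, the set $V$ is a $(K,D)$-sparse instance with $D=1+\min(Kd,|I|)$. For empty $I$, output zero.

**Sampling error.** Put $\omega_i=2n_i/\rho_i$ and $\mu=\sum_{i\in V}\omega_i\varsigma_iy_i(e_i)$. Averaging $\mu$ over the priorities gives $\sum_{i\in I}2\varsigma_iy_i(e_i)/\rho_i$. This has mean $n\tau$ and variance at most $4P$.

Given $I$, each retention indicator is correlated with at most $d^4$ of the indicators. The priorities therefore add variance at most
$$d^4\,\mathbb E\sum_{i\text{ crowded}}\frac{4n_i}{\rho_i^2}\le4P .$$
Thus $\mathbb E\mu=n\tau$ and $\operatorname{Var}\mu\le8P$.

**Estimating $\mu$.** Run the design of Proposition 4.3 once. The weights lie in $[2,2d^5]$, so they fall into $O(\log d)$ classes $A_l=\{i\in V:2^{l-1}<\omega_i\le2^l\}$. Apply the estimator to each class with $f_i=2^{-l}\omega_i\varsigma_iy_i$, multiply by $2^l$, and add. The result $\hat\mu$ is conditionally unbiased for $\mu$. By Cauchy–Schwarz, its conditional variance is at most
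$$C(\log d)\,D^{1/4+\varepsilon}\sum_{i\in V}\omega_i^2 .$$

For $a\in\{1/4,1/2\}$, Jensen's inequality gives $\mathbb E[D^a\mid i\in I]\le C\kappa_\pi^a$. So the uncrowded units contribute at most $C\kappa_\pi^aP$ to $\mathbb E[D^a\sum_{i\in V}\omega_i^2]$. The crowded units contribute at most $Cd\cdot d^4\cdot d^{-6}P$.

Hence $\hat\tau=\hat\mu/n$ is unbiased, with variance at most $Cd^{3\varepsilon}\kappa_\pi^{1/4}n^{-2}\sum_i1/\pi_i$. Replace $\varepsilon$ by $\varepsilon/3$. The linear case is the same with $a=1/2$. ∎

## C Estimation on Sparse Instances (Proposition 4.3)

Let $r=\beta K$ and $Y_i=f_i(Z)$. Constants $C$ depend only on $\beta$, $K$ and $\varepsilon$. We assume $\varepsilon\le1/4$ and prove the bound with $2\varepsilon$ in place of $\varepsilon$.

Section C.1 collects two lemmas, and Section C.2 defines the design. Section C.3 analyzes a linear estimator, Section C.4 estimates the coefficients of its error, and Section C.5 subtracts them.

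### C.1 Auxiliary Inequalities

We use two facts about multilinear polynomials of degree at most $2r$.

**(F1)** If such a polynomial takes values in a normed space and has norm at most $1$ on $\{0,1\}^m$, then each homogeneous part has norm at most $C$ on $[-2,2]^m$.

Indeed, convexity gives the bound $1$ on $[0,1]^m$. Interpolation along lines through the center of that cube gives a bound on $[-2,2]^m$. Interpolation along lines through the origin then isolates each part.

**(F2)** A real polynomial $P$ of this degree in independent uniform signs satisfies $\|P\|_2\le e^{2r}\|P\|_1$ (O'Donnell, 2014, Theorem 9.22).

Now consider functions on a product of countable sets, each containing a special value $\circ$, read as "off". We also write $\circ$ for the all-off vector. A function has *low order* if it is a sum of functions of at most $2r$ coordinates each. Let $x^{a\to s}$ be $x$ with coordinate $a$ set to $s$, and define
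$$\Delta_a^s\psi(x)=\psi(x^{a\to s})-\psi(x^{a\to\circ}),\qquad\Delta_T^s=\prod_{a\in T}\Delta_a^{s_a}.$$
Inclusion–exclusion gives $\psi(x)=\sum_T\Delta_T^{x_T}\psi(\circ)$. Let $\psi^{\ge l}$ be the part of this sum with $|T|\ge l$.

**Lemma C.1.**

(a) *Suppose $\phi$ has low order and $|\phi|\le1$. For any $x,s,s'$, put $q_{ab}=|\Delta_a^s\Delta_b^{s'}\phi(x)|$ for $a\neq b$, and $q_{aa}=0$. Then*
$$\sum_a|\Delta_a^s\phi(x)|\le C,\qquad\sum_a\Big(\sum_bq_{ab}\Big)^2\le C,\qquad\sum_{a,b}q_{ab}^{4/3}\le C.$$

(b) *Let $p\in\{1,2\}$, and suppose low-order functions $\psi_\alpha$ satisfy $\sum_\alpha|\psi_\alpha(x)|^p\le1$ for all $x$. If $X$ has independent coordinates with $\Pr(X_a\ne\circ)\le\delta\le1$, then*
$$\sum_\alpha\mathbb E|\psi_\alpha^{\ge l}(X)|^p\le C\delta^{lp/2}.$$

*Proof.* (a) Restrict $\phi$ to the Boolean cube in which coordinate $a$ chooses between $x_a$ and $s$. Its linear coefficients are $\phi(x^{a\to s})-\phi(x)$, and (F1) bounds the sum of their absolute values. The same holds with $\circ$ in place of $s$, which proves the first bound.

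Thus $(\Delta_a^s\phi)_a$ is a bounded $\ell_1$-valued function of low order. Restrict it in the same way, once with $s'$ and once with $\circ$. Evaluate the linear parts at random signs and apply (F1) and (F2). This gives $\sum_a\|q_{a\cdot}\|_2\le C$, and by symmetry $\sum_b\|q_{\cdot b}\|_2\le C$. The inequalities of Minkowski and Hölder now give
$$\Big(\sum_a\|q_{a\cdot}\|_1^2\Big)^{1/2}\le\sum_b\|q_{\cdot b}\|_2,\qquad\sum_{a,b}q_{ab}^{4/3}\le\Big(\sum_a\|q_{a\cdot}\|_2\Big)^{2/3}\Big(\sum_a\|q_{a\cdot}\|_1^2\Big)^{1/3}.$$

(b) Draw in advance the value that each coordinate takes when it is not off, and condition on these values. Then $\psi_\alpha$ is a multilinear polynomial in the independent bits $B_a=\mathbf 1\{X_a\ne\circ\}$. The function $\psi_\alpha^{\ge l}$ is the sum of its homogeneous parts $\psi_{\alpha,k}$ with $l\le k\le2r$.

The variable $B_a/\sqrt\delta$ has mean and variance at most $1$. It therefore has the same first two moments as some $B_a'\in[-2,2]$ that is an affine function of a uniform sign. The second moment of a multilinear polynomial depends only on these moments. By (F2),
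$$\mathbb E|\psi_{\alpha,k}(B)|^p\le\delta^{kp/2}\big(\mathbb E\psi_{\alpha,k}(B')^2\big)^{p/2}\le C\delta^{kp/2}\,\mathbb E|\psi_{\alpha,k}(B')|^p .$$
Sum over $\alpha$ and apply (F1) with the $\ell_p$ norm. ∎

**Lemma C.2.** *Let $(\xi_v)$ be independent, and let $\mathbb E_i$ integrate out $\xi_i$. For $i\in I$, let $X_i$ be a finite sum of bounded functions, each depending on $\xi_i$ and at most $r$ other variables. Suppose $|X_i|\le\delta^{-1}\mathbf 1_{B_i}$, where the event $B_i$ is determined by $\xi_i$ and has probability $\delta$. Then $W=\sum_i(X_i-\mathbb E_iX_i)$ satisfies*
$$\|W\|_2^2\le C|I|/\delta,\qquad\|W\|_p^2\le C_p\big(|I|/\delta+1/\delta^2\big)\quad(p\ge2).$$

*Proof.* Put $W_i=X_i-\mathbb E_iX_i$. Let a random set $R$ contain each index independently with probability $q$. Then $P_i(q)=\mathbb E_R\,\mathbb E[W_i\mid\xi_i,\xi_R]$ is a polynomial in $q$ of degree at most $r$, with $P_i(1)=W_i$. Also
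$$(1-q)\sum_iP_i(q)=\mathbb E_R\sum_{i\notin R}\mathbb E[W_i\mid\xi_i,\xi_R].$$

Given $R$ and $\xi_R$, the summands on the right are independent, centered, and bounded by $\delta^{-1}\mathbf 1_{B_i}+1$. By the Marcinkiewicz–Zygmund inequality, the squared $L^p$ norm of their sum is at most $C_p\|\sum_i(\delta^{-1}\mathbf 1_{B_i}+1)^2\|_{p/2}$. This obeys the stated bounds, since a binomial variable with mean $\mu$ has $L^{p/2}$ norm at most $C_p(1+\mu)$.

Finally, recover $\sum_iP_i(1)$ by interpolation from $r+1$ fixed values of $q$ in $[0,1/2]$. ∎

### C.2 The Design

*Main agents* will supply the estimate, and *pilots* will learn its error. The pilots are divided into folds $1,\dots,r+1$. A *layer* is a set of these folds, and $\Sigma$ is the set of all layers. Main agents use separate randomness in each layer, so that a fold sees only the layers containing it.

A *state* is either the symbol $*$, meaning "admit", or a subset of $\Sigma$. The empty subset is the off state $\circ$. Let $\mathcal S$ be the set of states.

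Let $\Theta$ consist of $2r+1$ equally spaced points from $1/3$ to $2/3$. Lagrange interpolation gives a function $w$ such that, for $\theta$ uniform on $\Theta$,
$$\mathbb E[w(\theta)P(\theta)]=P(0)\quad\text{for every polynomial $P$ of degree at most }2r.\tag{2}$$

**Individual variables.** Fix $\eta\in(0,1]$. Each agent $i$ independently draws:

- a fold $F_i$, uniform on $\{0,\dots,r+1\}$;
- a bit $m_i$ with mean $\eta$;
- a level $t_i\ge1$, with $\Pr(t_i=t)=2^{-t}$;
- *dials* $\theta_{i*}$ and $\theta_{i\sigma}$ for $\sigma\in\Sigma$, each uniform on $\Theta$.

The main agents are $M=\{i:F_i=0,\ m_i=1\}$. The pilots are the agents with $F_i\ge1$.

**Pair variables.** For each ordered pair $(i,a)$ of distinct agents, draw the following, independently given the dials:

- a state $s_{ia}$, equal to $*$ with probability $1-\theta_{a*}$ and otherwise a uniform subset of $\Sigma$;
- for each $\sigma$, the event that $i$ *vetoes* $a$ in layer $\sigma$, with probability $1-\theta_{i\sigma}(2-3\theta_{a\sigma})\in[0,1]$.

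Let $\nu_a$ denote the law of $s_{ia}$. It gives every state probability at least $1/C$.

Each pair variable is generated from its own uniform *seed*. Each seed is the sum modulo one of two independent uniform variables, one held by each agent of the pair. The *label* $\xi_i$ consists of the individual variables of $i$ and its shares of the seeds. The labels are independent. When $\mathbb E_i$ integrates out $\xi_i$, the seeds involving $i$ are independent and uniform.

**Assignment.** Let $\sigma(j)$ be the set of folds of the pilots in $V_j$, and let $\sigma_{-i}(j)$ be the same set for $V_j\setminus\{i\}$. A main agent $a\in V_j$ is *admitted at $j$* if $s_{pa}=*$ for all pilots $p\in V_j$.

A vector $x\in\mathcal S^V$ *blocks $i$ at $j$* if some $a\in V_j\setminus\{i\}$ with $F_a=0$ satisfies both of the following:

- $s_{pa}=*$ for all pilots $p\in V_j\setminus\{i\}$;
- $x_a$ is a set containing the layer $\sigma_{-i}(j)$.

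For a pilot $p$, put $x^p_a=s_{pa}$ if $a\in M$, and $x^p_a=\circ$ otherwise. Set $Z_j$ by the first rule that applies.

1. *Some agent is admitted at $j$.* If, in layer $\sigma(j)$, an admitted agent $a$ vetoes all other admitted agents and is vetoed by none of them, set $Z_j=e_a(j)$. There is at most one such agent. If there is none, set $Z_j=0$.
2. *The set $V_j$ contains a pilot.* Let $p$ be its pilot of highest level, breaking ties by index. Set $Z_j=0$ if $x^p$ blocks $p$ at $j$, and $Z_j=e_p(j)$ otherwise.
3. Set $Z_j=0$.

Rule 2 lets a pilot imitate the vetoes it would face as a main agent. Since $Z_j$ depends only on the labels in $V_j$, each monomial of $f_i(Z)$ depends on at most $r$ labels.

### C.3 The Linear Estimator

For $x\in(2^\Sigma)^V$, let $g_i(x)$ be the value of $f_i$ at $e_i$ after setting to zero every coordinate at which $x$ blocks $i$. Identify $x$ with a vector in $\{0,1\}^{V\times\Sigma}$. Then $g_i$ is a multilinear polynomial of degree at most $r$, bounded by $1$ on that cube. Write
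$$g(x)=\sum_{i\in A}g_i(x)=\sum_{S\subseteq V\times\Sigma}c_S\,x^S,$$
and let $T(S)$ be the set of agents appearing in $S$. The coefficients have four properties.

- **(G1)** $c_\emptyset=\sum_{i\in A}f_i(e_i)$, the quantity to be estimated.
- **(G2)** Each $c_S$ is determined by the folds and states. It does not involve the bits $m_a$ or the layer dials $\theta_{a\sigma}$.
- **(G3)** $\sum_{S\ne\emptyset}c_S^2\le CD|A|$. Indeed, by (F1) and Parseval's identity, the squared coefficients of each $g_i$ sum to at most $C$. Each nonempty $S$ occurs in at most $D$ of the $g_i$.
- **(G4)** If $c_S\neq0$, some fold $k\ge1$ belongs to none of the layers in $S$. Indeed, a monomial of $f_i$ involves at most $\beta$ layers, each with at most $K$ folds, and there are $\beta K+1$ pilot folds.

Define
$$X=\frac{r+2}{\eta}\sum_{i\in A\cap M}Y_i\,w(\theta_{i*})\prod_{\sigma\in\Sigma}w(\theta_{i\sigma}),\qquad u_{a\sigma}=\mathbf 1\{a\in M\}(1-2\theta_{a\sigma}).$$
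Given $M$, the variables $u_{a\sigma}$ are independent, centered, and bounded by $\mathbf 1\{a\in M\}$.

**Lemma C.3.** *We have $X=g(u)+W$, where $\mathbb EW=0$ and $\mathbb EW^2\le C|A|/\eta$.*

*Proof.* Fix the other labels and condition on $i\in M$. Averaging $Y_i$ over the seeds involving $i$ gives a sum over values of the pair variables, weighted by products of their probabilities. This is a polynomial in the dials of $i$. It has degree at most $2r$ in each dial, because a monomial of $f_i$ involves at most $r$ agents. By (2), the weights evaluate this polynomial with all dials of $i$ set to zero.

At that point, $s_{pi}=*$ for every $p$, and $i$ vetoes everyone. Another main agent $a$ vetoes $i$ in layer $\sigma$ with formal probability $1-2\theta_{a\sigma}=u_{a\sigma}$, which may be negative.

So $i$ is admitted at every $j\in N_i$, and no other agent can win under Rule 1. The value of $Z_j$ is $e_i(j)$ unless an admitted agent vetoes $i$ in layer $\sigma(j)=\sigma_{-i}(j)$, in which case it is zero. This is the definition of blocking.

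Hence $\mathbb E_i$ maps the $i$th summand of $X$, including its indicator of $i\in M$, to $g_i(u)$. Apply Lemma C.2. ∎

By (G1)–(G3), $X$ is unbiased, with variance at most $C|A|(1/\eta+\eta D)$. Taking $\eta=D^{-1/2}$ proves the linear part of Proposition 4.3. From now on, $\eta=D^{-1/4}$.

### C.4 Estimates from One Fold of Pilots

Fix a fold $k\ge1$. Call the folds, dials and seeds the *background*. The bits $m_a$ and the levels are independent of the background.

**What a pilot observes.** For $t\ge1$, put $h^t_p=t_p$ if $t_p\ge t$, and $h_p^t=\circ$ otherwise. For $i\in A$, let $\phi_i^t(x,h)$ be the outcome that $i$ would have in the following situation:

- $i$ is a pilot of fold $k$ and level $t$, with states $s_{ia}=x_a$;
- every other agent of fold $0$ is main;
- every other pilot $p$ has level $h_p$, where $\circ$ counts as level zero.

This function is determined by the background and does not involve $\xi_i$. It is bounded by $1$, has low order, and depends only on coordinates indexed by $\Gamma(i)$.

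An agent $a$ with $s_{ia}=\circ$ has no effect on the treatments in $N_i$. It is not admitted there, it does not block $i$, and it cannot block another pilot because $s_{ia}\ne*$. Likewise, a pilot of level below $t$ is never selected by Rule 2 on $N_i$. Therefore
$$Y_i=\phi_i^t(x^i,h^t)\quad\text{whenever }F_i=k\text{ and }t_i=t.$$

When $h=\circ$, agent $i$ outranks all other pilots. So $\phi_i^t(x,\circ)$ does not depend on $t$, and it equals $g_i(x)$ if $x$ has no entry $*$. Put
$$\Phi^t=\sum_{i\in A}\phi_i^t,\qquad\Phi(x)=\Phi^t(x,\circ),\qquad\gamma_T^s=\Delta_T^s\Phi(\circ),$$
where differences always act on $x$.

**Lemma C.4.** *There are estimates $\hat\gamma_T^s$, for $T\subseteq M$ with $|T|\in\{1,2\}$ and $s\in\mathcal S^T$, such that*
$$\mathbb E\sum_{T,s}(\hat\gamma_T^s-\gamma_T^s)^2\le CD^{1/4+2\varepsilon}|A|.$$
*As functions of the labels, they do not depend on the dials $\theta_{a\sigma}$ with $k\notin\sigma$.*

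*Proof.* There are boundedly many states, so we fix $s$ and $s'$ and write $\Delta_a=\Delta_a^s$ and $\Delta_{ab}=\Delta_a^s\Delta_b^{s'}$. We drop the states from other notation in the same way.

Each coordinate occurs in at most $D$ of the $\phi_i^t$. Lemma C.1(a) and Hölder's inequality therefore give, at every $(x,h)$,
$$\sum_a|\Delta_a\Phi^t|\le C|A|,\qquad\sum_a|\Delta_a\Phi^t|^2\le CD|A|,\tag{3}$$
$$\sum_{a\ne b}|\Delta_{ab}\Phi^t|^{4/3}\le CD^{1/3}|A|,\qquad\sum_a\Big(\sum_{b\ne a}|\Delta_{ab}\Phi^t|\Big)^2\le CD|A|.\tag{4}$$

*Step 1: raw statistics.* Let $L=\lceil\frac12\log_2D\rceil$. For $1\le t\le L$ and $T\subseteq M$, define
$$X_T^t=(r+2)2^t\sum_{i\in A:\ T\subseteq\Gamma(i)}\mathbf 1\{F_i=k,\ t_i=t\}\,Y_i\prod_{a\in T}\frac{\mathbf 1\{s_{ia}=s_a\}-\mathbf 1\{s_{ia}=\circ\}}{\nu_a(s_{ia})}.$$
The estimates will be computed from these statistics, the set $M$ and the laws $\nu_a$. If $F_i=k$, then every $j\in N_i$ has $k\in\sigma(j)$. The only layer dials that affect $Z_j$ are those of layer $\sigma(j)$. This proves the last assertion of the lemma.

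For the analysis, let $x$ be an auxiliary vector with independent coordinates given the labels: $x_a\sim\nu_a$ for $a\in M$, and $x_a=\circ$ otherwise. Let $\bar{\mathbb E}$ average over $x$ given the labels. Applying $\mathbb E_i$ to the $i$th summand gives
$$X_T^t=\bar{\mathbb E}\,\Delta_T\Phi^t(x,h^t)+W_T^t,$$
where $W_T^t$ has the form in Lemma C.2, with at most $D$ summands. Conditionally on the labels of $T$, that lemma gives $\|W_T^t\|_p^2\le C_p2^tD$.

Put $\lambda_t=D^\varepsilon(2^tD)^{1/2}$ for $t\ge0$, and $O_T^t=(|W_T^t|-\lambda_t)_+$. Taking $p$ large in terms of $\varepsilon$ gives
$$\mathbb E[(O_T^t)^2\mid T\subseteq M]\le CD^{-6}.\tag{5}$$
The statistics and differences indexed by $T$ vanish unless $T\subseteq\Gamma(i)$ for some $i\in A$. So at most $D|A|$ agents matter, each with at most $D^2$ partners.

Given only the background, the coordinates of $x$ and $h^t$ are independent. They differ from $\circ$ with probability at most $\eta$ and $2^{1-t}$, respectively. We apply Lemma C.1(b) under this conditional law.

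We also use an elementary fact. If $v'$ is the projection of $v$ onto an interval of length $2\lambda$ at distance $\delta$ from $\gamma$, then
$$|v'-\gamma|\le\max(|v-\gamma|,\delta)\quad\text{and}\quad|v'-\gamma|\le\delta+2\lambda.\tag{6}$$

*Step 2: pairs.* Take $t=\lceil\frac14\log_2D\rceil$, so that $2^{1-t}\le2\eta$ and $\lambda_t\le2D^{5/8+\varepsilon}$. Let $\hat\gamma_{ab}$ be the projection of $0$ onto $[X_{ab}^t-\lambda_t,X_{ab}^t+\lambda_t]$. Put $\psi_{ab}=\Delta_{ab}\Phi^t-\gamma_{ab}=(\Delta_{ab}\Phi^t)^{\ge1}$. By (6),
$$|\hat\gamma_{ab}-\gamma_{ab}|\le\min(|\gamma_{ab}|,2\lambda_t)+|\bar{\mathbb E}\psi_{ab}(x,h^t)|+O_{ab}^t.\tag{7}$$

For a random array $q$, define the seminorm
$$\|q\|_*^2=\mathbb E\sum_{a\in M}\Big(\sum_{b\in M\setminus\{a\}}|q_{ab}|\Big)^2.$$
Suppose $q$ is supported on $U\times U$ and is independent of $(m_a)_{a\in U}$. Expanding the square gives
$$\|q\|_*^2\le\eta^2\,\mathbb E\sum_{a\ne b}q_{ab}^2+\eta^3\,\mathbb E\sum_a\Big(\sum_{b\ne a}|q_{ab}|\Big)^2.\tag{8}$$

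For the first term of (7), use $\min(|\gamma|,2\lambda)^2\le|\gamma|^{4/3}(2\lambda)^{2/3}$. By (4) and (8), its squared seminorm is at most
$$C\big(\eta^2D^{1/3}\lambda_t^{2/3}+\eta^3D\big)|A|\le CD^{1/4+\varepsilon}|A|.$$

For the second term, Jensen's inequality lets us drop $\bar{\mathbb E}$. The array $\psi(x,h^t)$ depends on the bits, so we decouple. Let $R$ contain each agent independently with probability $\rho$. Let $x^R$ equal $x$ on $R$ and $\circ$ elsewhere. Since $\psi_{ab}$ does not depend on $x_a$ or $x_b$,
$$\mathbb E_R\big[\mathbf 1\{a,b\notin R\}\,\psi_{ab}(x^R,h^t)\big]=(1-\rho)^2P_{ab}(\rho).$$
Here $P_{ab}$ is a polynomial of degree at most $2r$ with $P_{ab}(1)=\psi_{ab}(x,h^t)$. By interpolation from $[0,1/2]$, it suffices to bound the array in brackets for each fixed $R$.

Inequality (8) applies to that array with $U=V\setminus R$. Lemma C.1(b) and (4) bound the first expectation in (8) by $C\eta D|A|$, and (4) bounds the second by $CD|A|$. The squared seminorm is thus at most $C\eta^3D|A|=CD^{1/4}|A|$.

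By (5), the third term has squared seminorm at most $CD|A|\cdot D^4\cdot D^{-6}$. Altogether,
$$\mathbb E\sum_{a\in M}\Big(\sum_{b\in M\setminus\{a\}}|\hat\gamma_{ab}-\gamma_{ab}|\Big)^2\le CD^{1/4+\varepsilon}|A|.\tag{9}$$
This implies the required bound for pairs.

*Step 3: single agents, adapting to the level.* We first estimate $\tilde\gamma_a=\bar{\mathbb E}\,\Delta_a\Phi(x)$. Start from $v_{a,0}=0$. For $t=1,\dots,L$, let $v_{a,t}$ be the projection of $v_{a,t-1}$ onto $[X_a^t-\lambda_t,X_a^t+\lambda_t]$. Let $\delta_{a,t}$ be the distance from $\tilde\gamma_a$ to this interval, and put $\delta_{a,0}=|\tilde\gamma_a|$. We claim that
$$(v_{a,L}-\tilde\gamma_a)^2\le9\delta_{a,L}^2+18\sum_{t=0}^L\lambda_t\delta_{a,t}.\tag{10}$$

To see this, use (6) and let $l$ be the last index with $\delta_{a,l}>\lambda_l$.

- If $l=L$, the final error is at most $3\delta_{a,L}$.
- If $l<L$, the squared error at step $l+1$ is at most $9\lambda_{l+1}^2\le18\lambda_l\delta_{a,l}$. A later step $t$ can raise it only to $\delta_{a,t}^2\le\lambda_t\delta_{a,t}$.
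- If there is no such index, the squared error is at most $\max_t\delta_{a,t}^2\le\max_t\lambda_t\delta_{a,t}$.

For $t\ge1$ we have $\delta_{a,t}\le|B_a^t|+O_a^t$, where
$$B_a^t=\bar{\mathbb E}\big[\Delta_a\Phi^t(x,h^t)-\Delta_a\Phi^t(x,\circ)\big].$$
Neither $B_a^t$ nor $\tilde\gamma_a$ depends on $m_a$, so restricting a sum to $a\in M$ gains a factor $\eta$. Apply Lemma C.1(b) in the variable $h$, with $x$ fixed, and use (3). This gives
$$\mathbb E\sum_{a\in M}|B_a^t|\le C\eta2^{-t/2}|A|,\qquad\mathbb E\sum_{a\in M}(B_a^L)^2\le C\eta2^{-L}D|A|.$$
Also $\mathbb E\sum_{a\in M}|\tilde\gamma_a|\le C\eta|A|$ by (3). By (5), the terms $O_a^t$ contribute at most $C|A|$ to the expected sum of (10). Hence
$$\mathbb E\sum_{a\in M}(v_{a,L}-\tilde\gamma_a)^2\le C(L+1)\,\eta D^{1/2+\varepsilon}|A|\le CD^{1/4+2\varepsilon}|A|.\tag{11}$$

*Step 4: single agents, removing the other main agents.* Expanding $\Delta_a^s\Phi$ around $\circ$ gives
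$$\tilde\gamma_a=\gamma_a^s+\sum_{b\in M\setminus\{a\}}\sum_{s'}\nu_b(s')\,\gamma_{ab}^{s,s'}+\bar{\mathbb E}(\Delta_a^s\Phi)^{\ge2}(x).$$
Accordingly, define
$$\hat\gamma_a^s=v_{a,L}-\sum_{b\in M\setminus\{a\}}\sum_{s'}\nu_b(s')\,\hat\gamma_{ab}^{s,s'}.$$

Its error has three parts. The first two are controlled by (11) and (9). The third is the remainder $\bar{\mathbb E}(\Delta_a^s\Phi)^{\ge2}(x)$, which does not depend on $m_a$. By Lemma C.1(b) and (3), its expected sum of squares over $a\in M$ is at most $C\eta\cdot\eta^2D|A|=CD^{1/4}|A|$. ∎

### C.5 Proof of Proposition 4.3

Consider the nonempty sets $S$ for which some pilot fold lies in none of the layers of $S$, and let $k(S)$ be the first such fold. By (G4), all other nonempty $S$ have $c_S=0$.

Write $S_a=\{\sigma:(a,\sigma)\in S\}$. For every fold, $\Phi$ agrees with $g$ on vectors with no entry $*$. Inclusion–exclusion therefore gives
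$$c_S=\sum_{s:\ s_a\subseteq S_a\text{ for }a\in T(S)}(-1)^{\sum_a|S_a\setminus s_a|}\,\gamma^s_{T(S)} .$$

If $T(S)\subseteq M$ and $|T(S)|\le2$, define $\hat c_S$ by the same formula, using the estimates from fold $k(S)$. Otherwise put $\hat c_S=0$. The estimator is
$$\hat\mu=X-\sum_{S\ne\emptyset}\hat c_S\,u^S .$$
By Lemma C.3,
$$\hat\mu-c_\emptyset=W+\sum_{k=1}^{r+1}\ \sum_{S:\,k(S)=k}(c_S-\hat c_S)\,u^S .$$

Fix $k$, and condition on everything in the labels except the dials $\theta_{a\sigma}$ with $k\notin\sigma$. By (G2) and Lemma C.4, the coefficients in the $k$th inner sum are then constants. Its monomials $u^S$ involve only the remaining dials. They are centered, mutually orthogonal, and bounded by $\mathbf 1\{T(S)\subseteq M\}$.

Consequently $\hat\mu$ is unbiased, and
$$\operatorname{Var}\hat\mu\le\frac{C|A|}\eta+C\,\mathbb E\sum_{S\ne\emptyset}\mathbf 1\{T(S)\subseteq M\}(c_S-\hat c_S)^2 .$$
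The sets with $|T(S)|\le2$ contribute at most $CD^{1/4+2\varepsilon}|A|$, by Lemma C.4. The others contribute at most $C\eta^3D|A|$, by (G2) and (G3). Since $\eta=D^{-1/4}$, the variance is at most $CD^{1/4+2\varepsilon}|A|$.

The design does not depend on $A$. The estimator uses $O(|V|^2\log D)$ statistics, each a sum of at most $|V|$ terms, so the procedure runs in polynomial time. ∎
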